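\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\dsym}{d_{\mathrm{sym}}}
\newcommand{\mk}{\mathfrak{m}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmhoro}{Theorem~\ref{thm:horo}}
\newtheorem*{thmbus}{Theorem~\ref{thm:busemann}}
\newtheorem*{thmqi}{Theorem~\ref{thm:qi}}
\newtheorem*{thmdistinct}{Theorem~\ref{thm:distinct}}
\numberwithin{equation}{section}

\begin{document}

\title[Reversed horoboundary and quasi-isometries]
{The Reversed Horoboundary and the Quasi-isometries of Thurston's Lipschitz Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

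\begin{abstract}
We determine the horofunction boundary of Teichm\"uller space for the reverse
of Thurston's Lipschitz metric, answering a question of Walsh, and we find its
Busemann points and detour metric. We also extend Walsh's two rigidity theorems
from isometries to quasi-isometries. The surfaces he excluded are exactly those
for which the extended statements fail.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=S_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures,
whose complexity $d:=3g-3+n$ is at least one. Write $\T=\T(S)$ for its
Teichm\"uller space, $\ML$ for the space of compactly supported measured
laminations, and $\Mod$ for the extended mapping class group. Thurston's
asymmetric distance $L(x,y)$ is the logarithm of the least Lipschitz constant of
a homeomorphism from $x$ to $y$ isotopic to the identity. By~\cite{Th},
\[
L(x,y)=\log\Lambda(x,y),\qquad\text{where}\quad
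\Lambda(x,y):=\max_{\eta\in\ML\setminus0}\frac{\ell_y(\eta)}{\ell_x(\eta)}.
\]

Walsh~\cite{W} identified the horofunction boundary of $L$ with the Thurston
boundary $\PML$. He deduced that, outside a short list of surfaces, every
isometry of $L$ is a mapping class and the isometry type of $\T(S)$ determines
$S$. He left open the horofunction boundary of the reversed metric
$L^*(x,y):=L(y,x)$. Here we find that boundary, and we prove both rigidity
theorems for quasi-isometries.

Our description has three ingredients. An \emph{ergodic family} is a tuple
$(\mu_1,\dots,\mu_k)$ of ergodic measured laminations that are pairwise
non-proportional and have pairwise zero intersection number. A \emph{multicurve}
is a tuple $(\alpha_1,\dots,\alpha_k)$ of distinct disjoint essential simple
closed curves. We write $\cP_k\subset\ML^k$ for the closure of the set of
weighted multicurves $(c_1\alpha_1,\dots,c_k\alpha_k)$, with $c_j\ge0$.
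Finally, a \emph{noded surface} $X$ is a possibly empty multicurve $\Gamma$ of
\emph{nodes}, together with a complete finite-area hyperbolic structure on
$S\setminus\Gamma$. Let $\ML_\Gamma$ consist of the laminations whose support is
disjoint from $\Gamma$. If $i(\nu,\Gamma)=0$, we put
\[
\|\nu\|_X:=\max\Big\{\max_{\eta\in\ML_\Gamma\setminus0}\frac{i(\nu,\eta)}{\ell_X(\eta)},\
\max_{\gamma\in\Gamma}\,(\text{weight of $\gamma$ in $\nu$})\Big\},
\]
an empty maximum being zero. Fix a base-point $b\in\T$.

\begin{thmhoro}
The horofunctions of $L^*$ are exactly the functions
\[
\xi(x)=\log\Big(\Big\|\sum_{j=1}^k\ell_x(\mu_j)\,\nu_j\Big\|_X\Big/
\Big\|\sum_{j=1}^k\ell_b(\mu_j)\,\nu_j\Big\|_X\Big),
\]
where $(\mu_j)$ is an ergodic family, $(\nu_j)$ is a non-zero element of $\cP_k$,
and $X$ is a noded surface whose nodes cross none of the $\nu_j$.
The limits of sequences obtained by Dehn twisting a point of $\T$ along a
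multicurve are dense among them.
\end{thmhoro}

No relation between the $\mu_j$ and the $\nu_j$ is required. We show that
$\cP_k$ contains every ergodic family of length $k$, and that for $k\le2$ it
consists of all tuples with pairwise zero intersection number. So the list is in
closed form when $d\le2$. For $k\ge3$ we have no finite test for membership of
$\cP_k$.

The Busemann points are much simpler.

\begin{thmbus}
For $\mu\in\ML\setminus0$ with ergodic components $\mu_j$, let
\[
\xi_\mu(x):=\log\Big(\max_j\ell_x(\mu_j)\Big/\max_j\ell_b(\mu_j)\Big).
\]
Then $[\mu]\mapsto\xi_\mu$ is a bijection from $\PML$ to the set of Busemann
points of $L^*$. The detour distance between $\xi_\mu$ and $\xi_\rho$ is
$\log(\max_jf_j/\min_jf_j)$ if $\rho=\sum_jf_j\mu_j$ with all $f_j>0$, and is
infinite otherwise.
\end{thmbus}

In particular, every geodesic line of $L$ converges in the backward direction to
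some $\xi_\mu$. The detour distance is the one Walsh found for
$L$~\cite[Corollary~6.5]{W}. All horofunctions of $L$ are Busemann, whereas for
$L^*$ this holds only when $d=1$ (Corollary~\ref{cor:differ}).

Now let $\dsym:=L+L^*$. A map $f\colon\T(S)\to\T(S')$ is a \emph{quasi-isometry}
of $L$ if, for some $K$, its image is $K$-dense for $\dsym$ and
\[
K^{-1}L(x,y)-K\le L(f(x),f(y))\le KL(x,y)+K\qquad\text{for all $x$ and $y$.}
\]
It is a \emph{rough isometry} if moreover $L(f(x),f(y))-L(x,y)$ is bounded.

\begin{thmqi}
If $S$ is not $S_{0,4}$, $S_{1,1}$, or $S_{1,2}$, then every quasi-isometry of
$(\T(S),L)$ is at bounded $\dsym$-distance from an element of $\Mod$.
For each of these three surfaces, the conclusion fails even for rough isometries.
\end{thmqi}

\begin{thmdistinct}
Let $S$ and $S'$ be non-homeomorphic. Then $(\T(S),L)$ and $(\T(S'),L)$ are
quasi-isometric if and only if $\{S,S'\}$ is one of
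\[
\{S_{1,1},S_{0,4}\},\qquad\{S_{1,2},S_{0,5}\},\qquad\{S_{2,0},S_{0,6}\}.
\]
In these cases they are roughly isometric.
\end{thmdistinct}

The strongest earlier rigidity results for $L$ known to us are due to
Dumas--Lenzhen--Rafi--Tao~\cite{DLRT}, Pan~\cite{Pan}, and
Huang--Ohshika--Papadopoulos~\cite{HOP}. They remove the exceptions from Walsh's
theorem on isometries and give local and infinitesimal versions of it.
For the Teichm\"uller metric $d_T$, quasi-isometric rigidity is a theorem of
Eskin--Masur--Rafi~\cite{EMR} and Bowditch~\cite{Bow}, and we rely on it.
It does not transfer directly, because Choi and Rafi~\cite{CR} showed that the
identity map is not a quasi-isometry between $\dsym$ and $d_T$.
We show that another, coarsely equivariant, map is one.

Section~\ref{sec:background} collects background. Section~\ref{sec:multi} studies
limits of multicurves and of mapping classes. We determine the reversed boundary
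in Section~\ref{sec:horo} and its Busemann points in Section~\ref{sec:busemann}.
Quasi-isometries are treated in Section~\ref{sec:qi}, which uses only
Section~\ref{sec:background}.

\section{Horofunctions and measured laminations}
\label{sec:background}

For $z\in\T$, let $\psi_z(x):=L(z,x)-L(z,b)$. The closure of these functions, for
locally uniform convergence, is the horofunction compactification of $L^*$.
The functions added in taking the closure are its \emph{horofunctions}, and from
now on the word refers to $L^*$. By~\cite{Th,PT}, the metric $L^*$ satisfies
Assumptions 1--4 of~\cite{W}. So we have the following from~\cite[\S2, \S5]{W}.

The horofunctions form a set that is closed under pointwise limits. A convergent
sequence $\psi_{z_n}$ has a horofunction as its limit if and only if
$L(z_n,b)\to\infty$. A \emph{Busemann point} is the limit of an almost-geodesic.
A horofunction $\xi$ is Busemann if and only if there is a sequence $z_n$ with
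\begin{equation}\label{eq:bus}
\psi_{z_n}\to\xi\qquad\text{and}\qquad L(z_n,b)+\xi(z_n)\to0.
\end{equation}
Any sequence going to infinity along an almost-geodesic with limit $\xi$ will do.
By \cite[Lemmas~5.1 and~5.2]{W}, the \emph{detour cost} from a Busemann point
$\xi$ to a horofunction $\xi'$ is $H(\xi,\xi')=\sup_{\T}(\xi'-\xi)$.
The \emph{detour distance} is $H(\xi,\xi')+H(\xi',\xi)$.

We use the following standard facts about laminations~\cite{FLP,PH}.
An ergodic family has at most $d$ members. Any set of laminations with pairwise
zero intersection number lies in the cone spanned by an ergodic family.
If $s_n\ell_{y_n}\to i(\nu,\cdot)$ on curves, then the convergence is uniform on
compact subsets of $\ML$. Every $i(\nu,\cdot)$ is such a limit with all $y_n$ in
the orbit $\Mod\cdot b$.

If $y'$ is obtained from $y$ by twisting along a weighted multicurve $\lambda$,
in the same direction on all components, then it is well known that
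\begin{equation}\label{eq:quake}
|\ell_{y'}(\eta)-\ell_y(\eta)|\le i(\lambda,\eta)
\qquad\text{and}\qquad
|\ell_{y'}(\eta)-i(\lambda,\eta)|\le\ell_y(\eta).
\end{equation}
Broken geodesics give all of this except
$i(\lambda,\eta)\le\ell_y(\eta)+\ell_{y'}(\eta)$. For that, compare the two
geodesic representatives of a curve $\eta$ in each strip between consecutive
lifts of $\lambda$. Their signed offsets on the two sides of the strip differ by
at most the sum of their lengths in it, and over one period these differences add
up to $i(\lambda,\eta)$. In particular, if $T=\prod_jT_{\alpha_j}^{k_j}$ is a
product of Dehn twists along a multicurve, with the $k_j$ of one sign, then
\begin{equation}\label{eq:twist}
\Big|\ell_y(T\eta)-\sum_j|k_j|\,i(\alpha_j,\eta)\,\ell_y(\alpha_j)\Big|\le\ell_y(\eta).
\end{equation}

A \emph{marking} $\mk$ consists of a pants decomposition $P$ and, for each
$\alpha\in P$, a \emph{dual} curve $\beta_\alpha$ that crosses $\alpha$ minimally
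and misses the rest of $P$. We write $\bar\alpha:=\beta_\alpha$ and
$\bar\beta_\alpha:=\alpha$. The symbols $\lesssim$ and $\asymp$ hide
multiplicative constants depending only on the surfaces.
By~\cite[Proposition~3.2]{LRT}, for every marking, every $y\in\T$, and every
curve $\eta$,
\begin{equation}\label{eq:marking}
\ell_y(\eta)\lesssim\sum_{\delta\in\mk}i(\eta,\delta)\,\ell_y(\bar\delta).
\end{equation}

Given a curve $\gamma$, choose Dehn--Thurston coordinates~\cite{PH} in which it is
a pants curve. Let $m(\eta)=i(\eta,\gamma)$ and $t(\eta)$ be the two coordinates
belonging to $\gamma$. When $m(\eta)=0$, the coordinate $t(\eta)$ is defined up to
sign, and $|t(\eta)|$ is the weight of $\gamma$ in $\eta$. The twist $T_\gamma$
adds $m$ to $t$ and fixes the other coordinates. Counting crossings in an annulus
around $\gamma$ gives the standard estimate
\begin{equation}\label{eq:dt}
|m(\eta)t(\eta')-m(\eta')t(\eta)|\le i(\eta,\eta')+C\,m(\eta)m(\eta').
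\end{equation}

\begin{lemma}\label{lem:lengths}
Let $(\mu_j)$ be an ergodic family. The positive multiples of the vectors
$(\ell_x(\mu_j))_j$, with $x\in\T$, are dense in $\R_+^k$.
\end{lemma}

\begin{proof}
Let $a\in\R_+^k$ and $\epsilon>0$. By~\cite[Lemma~6.3]{W}, there are curves
$\delta_j$ with $i(\delta_j,\mu_j)>0$ and
$i(\delta_j,\mu_l)<\epsilon\,i(\delta_j,\mu_j)$ for $l\ne j$. Starting at $b$,
twist successively along $Ra_j\delta_j/i(\delta_j,\mu_j)$, for $j=1,\dots,k$.
Apply the second inequality of~\eqref{eq:quake} to $\mu_j$ at the $j$th step, and
the first at the other steps. The resulting point $x$ satisfies
$\ell_x(\mu_j)/R=a_j+O(\epsilon)+O(1/R)$.
\end{proof}

\section{Limits of multicurves}
\label{sec:multi}

Lenzhen and Masur~\cite[Theorem~C]{LM} approximated the ergodic measures of a
minimal foliation by disjoint curves. We need the curves to be also nearly dual to
the measures, as in~\cite[Lemma~6.3]{W}. Our proof uses linear complexity in the
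manner of Boshernitzan~\cite{Bos}.

\begin{lemma}\label{lem:ergodic}
Let $(\mu_j)$ be an ergodic family. There are multicurves
$(\alpha^n_1,\dots,\alpha^n_k)$ with $[\alpha_j^n]\to[\mu_j]$ for each $j$, and
with the following properties. If $\mu_j$ is a weighted curve, then $\alpha_j^n$
is that curve. Otherwise, $i(\alpha_j^n,\mu_j)>0$ and
$i(\alpha^n_j,\mu_l)/i(\alpha^n_j,\mu_j)\to0$ for all $l\ne j$.
\end{lemma}

\begin{proof}
The curves constructed for a minimal component of the union of the supports will
lie arbitrarily close to that component. So we may assume that all the $\mu_j$
are supported on one minimal lamination $\lambda$ without closed leaves.

Take a short geodesic arc $I$ transverse to $\lambda$, with endpoints off
$\lambda$, and scale so that $\mu_j(I)=1$. Cutting along $I$ divides $\lambda$
into finitely many bands of parallel leaf segments. Call a passage through a band
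a \emph{step}. Collapsing the bands gives a train track carrying $\lambda$. Hence
the vectors $v_j$ of $\mu_j$-widths of the bands are distinct, and carried curves
converge to $[\mu_j]$ if the frequencies with which they use the bands converge
to $v_j$.

The $\mu_j$ are mutually singular and non-atomic on $I$. By the theorems of
Birkhoff, Lebesgue, and Egorov, there are sets $E_j\subset I\cap\lambda$, missing
the boundary leaves and with $\mu_j(E_j)>19/20$, such that, uniformly for
$p\in E_j$:
\begin{itemize}
\item[(a)] the frequencies along the leaf from $p$, in either direction, tend to $v_j$;
\item[(b)] $\mu_l(J')/\mu_j(J')\to0$ for $l\neq j$, as an interval $J'\ni p$ shrinks.
\end{itemize}

Group the points of $I\cap\lambda$ by the bands their leaves follow for $n$ steps
in each direction. Each step creates a bounded number of new division points, so
we get at most $Cn$ intervals. Their lengths tend to zero, since distinct leaves
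cannot remain parallel forever in both directions. The intervals $J$ with
$\mu_j(J)<1/(4Cn)$ have total $\mu_j$-measure at most $1/4$. Those with
$\mu_j(J\setminus E_j)>\mu_j(J)/10$ have total measure at most $1/2$.
Let $J_j$ be an interval of neither kind.

Choose a $\mu_j$-random point of $J_j$ and a random direction. The first return
map to $J_j$ preserves this distribution, and by Kac's lemma the mean return time
is at most $4Cn$ steps. So there is a leaf segment $\sigma_j$, of at most $80Cn$
steps, that meets $J_j$ only at three successive points $p_0,p_1,p_2$, all in
$E_j$. Both return times tend to infinity with $n$, because $\lambda$ has no
closed leaf.

We make a simple closed curve $\alpha_j^n$ as follows. If two successive
crossings of $J_j$ have the same direction, close up the part of $\sigma_j$
between them along $J_j$. Otherwise the crossings at $p_0$ and $p_2$ have the
same direction. If $p_1\notin[p_0,p_2]$, close up $\sigma_j$ along $[p_0,p_2]$.
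If $p_1\in[p_0,p_2]$, follow $\sigma_j$ from $p_0$ to $p_1$, then $J_j$ to $p_2$,
then $\sigma_j$ backwards to $p_1$, and then $J_j$ to $p_0$. The two strands at
$p_1$ touch without crossing, and we push them apart.

In each case the curve is carried by the track, so $[\alpha_j^n]\to[\mu_j]$
by~(a). The closing arcs at the two ends of each leaf segment lie on opposite
sides of the leaf. Hence a lift of the curve crosses no leaf twice, and
$i(\alpha_j^n,\mu_l)=\mu_l(J')$ for all $l$, where $J'$ is the union of the
closing arcs. This is an interval with distinct endpoints in $E_j$, so
$\mu_j(J')>0$, and (b) gives the claim about intersection numbers.

It remains to prove disjointness. Suppose that $\sigma_j$ meets $J_l$ after
$a\le80Cn$ steps, where $l\ne j$. Apply (a) at $p_0$ for $a$ steps and for $a+n$
steps. This shows that the frequencies over the next $n$ steps of the leaf are
$v_j+o(1)$. But these steps are also followed by a point of $E_l\cap J_l$, so the
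frequencies are $v_l+o(1)$. This is impossible for large $n$. Thus $\sigma_j$
misses $J_l$ whenever $l\neq j$, and the curves are disjoint.
\end{proof}

\begin{lemma}\label{lem:orbit}
If $\alpha$ and $\alpha'$ are multicurves with $k$ components, then there are
$g_n\in\Mod$ such that $[g_n\alpha'_j]\to[\alpha_j]$ for every $j$.
\end{lemma}

\begin{proof}
We may assume $k=d$. Call two ordered pants decompositions equivalent if their
orbits have the same closure in $\PML^d$. If they differ by an elementary move in
place $j$, then they are equivalent, since twisting either one along the $j$th
curve of the other makes it converge to the other. Any two unordered pants
decompositions are joined by such moves~\cite{HT}.

It therefore suffices to transpose two curves bounding a common pair of pants,
since these transpositions generate all permutations. The two curves lie in one
component $Y$ of the complement of the others. If $Y$ is a five-holed sphere, the
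pentagon of elementary moves transposes them. Otherwise $Y$ is a two-holed torus.
After at most one move both curves are non-separating in $Y$, and then a
homeomorphism supported in $Y$ transposes them.
\end{proof}

In the next two lemmas, $m$ and $t$ are the coordinates belonging to a curve
$\gamma$.

\begin{lemma}\label{lem:slope}
Let $\eta^1_n,\dots,\eta^q_n$ be sequences in $\ML$. Suppose that
$m_n:=\max_am(\eta_n^a)$ is positive and tends to zero, and that
$i(\eta^a_n,\eta_n^{a'})=o(m_n)$ for all $a$ and $a'$. Then there are
$\tau_n\in\R$ such that $t(\eta_n^a)-\tau_nm(\eta^a_n)\to0$ for every $a$.
\end{lemma}

\begin{proof}
Let $\tau_n$ be the value of $t/m$ at a lamination attaining $m_n$, and
divide~\eqref{eq:dt} by $m_n$.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $(\nu_j)\in\cP_k$ satisfy $i(\nu_j,\gamma)=0$ for all $j$, and let $r>0$.
Multiplying the weight of $\gamma$ in every $\nu_j$ by $r$ gives another element
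of $\cP_k$.
\end{lemma}

\begin{proof}
Let $(\nu_j^n)$ be weighted multicurves converging to $(\nu_j)$. If infinitely
many of them do not cross $\gamma$, simply rescale the component $\gamma$ when it
is present. Otherwise, take $\tau_n$ from Lemma~\ref{lem:slope} and apply
$T_\gamma^{\lfloor(r-1)\tau_n\rfloor}$. This changes each $t(\nu_j^n)$ to
$rt(\nu_j^n)+o(1)$ and fixes the other coordinates.
\end{proof}

Rescaled limits of mapping classes have been studied before; see~\cite{Iv}.
We need the following description of them.

\begin{proposition}\label{prop:limitmap}
Let $(\mu_j)$ be an ergodic family, let $h_n\in\Mod$, and let $s_n>0$ tend to
zero. Suppose that $s_nh_n\delta\to\sum_jB_j(\delta)\mu_j$ for every curve
$\delta$. Then there is $(\nu_j)\in\cP_k$ with $B_j(\delta)=i(\nu_j,\delta)$ for
all $j$ and $\delta$.
\end{proposition}

\begin{proof}
Fix $\epsilon>0$ and a finite filling set $\Delta$ of curves. Take a multicurve
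$\alpha$ from Lemma~\ref{lem:ergodic} for which the ratios in that lemma are less
than $\epsilon$. We claim that there are $c_j^n\ge0$ with
\begin{equation}\label{eq:coord}
\Big|\lim_nc_j^n\,i(\alpha_j,s_nh_n\delta)-B_j(\delta)\Big|\le\epsilon\sum_lB_l(\delta),
\qquad\text{for all $j$ and all $\delta\in\Delta$.}
\end{equation}

If $\mu_j$ is not a weighted curve, take $c_j^n:=1/i(\alpha_j,\mu_j)$.
If $\mu_j=u\alpha_j$, consider the sequences $s_nh_n\delta$, with
$\delta\in\Delta$, and take $\gamma=\alpha_j$. Their limits do not cross
$\gamma$, and their mutual intersection numbers are $O(s_n^2)$. Also
$m_n\ge s_n$, because $h_n\Delta$ fills. So Lemma~\ref{lem:slope} applies, and
$|\tau_n|\,i(\alpha_j,s_nh_n\delta)$ tends to the weight $uB_j(\delta)$ of
$\alpha_j$ in the limit. Take $c_j^n:=|\tau_n|/u$. This proves the claim.

The expression under the limit in~\eqref{eq:coord} is the intersection number of
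$\delta$ with the $j$th entry of the weighted multicurve
$(c_j^ns_nh_n^{-1}\alpha_j)_j$. Let $\epsilon\to0$, let $\Delta$ exhaust the
curves, and choose $n$ large at each stage. The resulting weighted multicurves are
bounded, and any limit point of them is the required tuple.
\end{proof}

By Lemma~\ref{lem:ergodic}, ergodic families belong to $\cP_k$. For $k=1$ we have
$\cP_1=\ML$, and the case $k=2$ is as follows.

\begin{proposition}\label{prop:two}
If $d\ge2$, then $\cP_2=\{(\nu_1,\nu_2)\mid i(\nu_1,\nu_2)=0\}$.
\end{proposition}

\begin{proof}
We first show that $\cP_d$ is preserved by replacing $\nu_p$ with $\nu_p+a\nu_q$,
where $p\neq q$ and $a>0$. This operation is continuous and commutes with $\Mod$.
So, by Lemma~\ref{lem:orbit}, it is enough to apply it to the weightings of one
pants decomposition $\alpha$. Choose $\alpha$ so that $\alpha_p$ and $\alpha_q$
bound a common pair of pants. Replace $\alpha_q$ with a dual curve $\alpha_q'$,
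and $\alpha_p$ with a curve $\alpha_p'$ that crosses both $\alpha_p$ and
$\alpha_q$, to get a new pants decomposition. Twist it along $\alpha_p$ and
$\alpha_q$ at suitable rates. In the limit we get $\alpha_q$ in place $q$, and any
prescribed positive combination of $\alpha_p$ and $\alpha_q$ in place $p$.

Now let $i(\nu_1,\nu_2)=0$. Since $\cP_2$ is closed, we may assume that
$\nu_1=\sum_l\rho_l$ and $\nu_2=\sum_lc_l\rho_l$, where $(\rho_1,\dots,\rho_k)$ is
an ergodic family and $0<c_1<\dots<c_k$. Pad this family with zeros to get an
element of $\cP_d$. Our operations turn its entries into the sums
$\sigma_l:=\rho_l+\dots+\rho_k$. Then $\nu_1=\sigma_1$, and
$\nu_2=c_1\sigma_1+\sum_{l\ge2}(c_l-c_{l-1})\sigma_l$ can be formed in the second
place. The reverse inclusion is clear.
\end{proof}

\section{The horoboundary of the reversed metric}
\label{sec:horo}

Let $X$ be a noded surface with nodes $\Gamma$, and choose a marking whose pants
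decomposition contains $\Gamma$. For $X_n\in\T$, we write $X_n\to X$ if, in the
associated Fenchel--Nielsen coordinates, the lengths of the nodes tend to zero,
their twists (measured in turns) are bounded, and the other coordinates converge
to those of $X$. Then $\ell_{X_n}\to\ell_X$ uniformly on compact subsets of
$\ML_\Gamma$.

Let $w_n(\gamma)$ be the full width of the standard collar of $\gamma\in\Gamma$
in $X_n$. It tends to infinity, while the boundary of the collar has bounded
length. Fix a perpendicular $c$ crossing the collar. The dual $\beta_\gamma$ is
represented by a loop made of $i(\beta_\gamma,\gamma)\le2$ traversals of $c$,
joined by arcs of bounded length outside the collar. So
\begin{equation}\label{eq:dual}
\ell_{X_n}(\beta_\gamma)=i(\beta_\gamma,\gamma)\,w_n(\gamma)+O(1).
\end{equation}

Lenzhen, Rafi, and Tao~\cite[Theorem~E]{LRT} computed $L$ from finitely many
curves, up to a bounded error. We need a version in which the error tends to zero.

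\begin{proposition}\label{prop:thin}
Let $X_n\to X$ and $\epsilon>0$. For $y\in\T$, put
\[
M_n(y):=\max\Big\{\max_{\eta\in\ML_\Gamma\setminus0}\frac{\ell_y(\eta)}{\ell_{X_n}(\eta)},\
\max_{\gamma\in\Gamma}\frac{\ell_y(\gamma)}{\ell_{X_n}(\gamma)},\
\max_{\gamma\in\Gamma}\frac{\ell_y(\beta_\gamma)}{\ell_{X_n}(\beta_\gamma)}\Big\}.
\]
The following hold uniformly over all $y$ with systole at least $\epsilon$.
\begin{itemize}
\item[(i)] For each $\gamma\in\Gamma$, there is an integer $k$ with
$\ell_y(T_\gamma^k\beta_\gamma)=O(\Lambda(X_n,y))$.
\item[(ii)] $\Lambda(X_n,y)=(1+o(1))M_n(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $F:=\Lambda(X_n,y)\ge1$ and $M:=M_n(y)\le F$. By~\cite{Th}, there is an
$F$-Lipschitz map $f\colon X_n\to y$ isotopic to the identity. We lift it to the
universal covers. The constants $C$ below do not depend on $n$ or $y$.

Fix $\gamma\in\Gamma$, and abbreviate $\beta:=\beta_\gamma$, $w:=w_n(\gamma)$, and
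$\ell:=\ell_{X_n}(\gamma)$. Choose a lift of the collar, and let $\gamma$ also
denote the deck transformation generating its stabiliser. Let $A$ be the axis of
$\gamma$ in the universal cover of $y$. If $p$ is on the boundary of the lifted
collar, then $\gamma$ moves $f(p)$ by at most $CF$. Since
$\ell_y(\gamma)\ge\epsilon$, it follows that $f(p)$ is within $CF$ of $A$.

Let $q$ and $q'$ be the endpoints of a lift of $c$. Let $s$ be the signed distance
along $A$ from the projection of $f(q)$ to that of $f(q')$. Then
\begin{equation}\label{eq:offset}
d\big(f(\gamma^jq),f(\gamma^{j'}q')\big)\le|s+(j'-j)\ell_y(\gamma)|+CF,
\qquad\text{for all $j,j'\in\mathbb{Z}$.}
\end{equation}
Choose $k$ with $|s+k\ell_y(\gamma)|\le\ell_y(\gamma)$, and note that
$\ell_y(\gamma)\le F\ell\le CF$. With the right orientation of $\gamma$, the curve
$T_\gamma^k\beta$ is obtained from $\beta$ by replacing $c$ with a path that lifts
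to one from $q$ to $\gamma^kq'$. So~\eqref{eq:offset} gives
$\ell_y(T^k_\gamma\beta)\le CF$, which is (i). By~\eqref{eq:twist}, we now have
$\ell_y(\beta)\ge i(\beta,\gamma)|s|-CF$. Together with~\eqref{eq:dual}, this gives
\begin{equation}\label{eq:s}
|s|\le Mw+CF.
\end{equation}

For (ii), take an ergodic lamination $\eta$ with $\ell_y(\eta)=F\ell_{X_n}(\eta)$.
The map $f$ must send its leaves to geodesics and stretch them by exactly $F$.
If $i(\eta,\Gamma)=0$, then $\eta$ is in $\ML_\Gamma$ or is a weighted node, and
so $F=M$. Otherwise, a leaf crosses the collar of some $\gamma\in\Gamma$. Lift the
crossing to a segment $\sigma$. Its endpoints are within $C$ of $\gamma^jq$ and
$\gamma^{j'}q'$, for some $j$ and $j'$. Put $D:=|j-j'|$. The endpoints are on
opposite sides of the core, each at distance $w/2$ from it, so hyperbolic
trigonometry gives $|\sigma|\ge w+D\ell-C$. By~\eqref{eq:offset}
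and~\eqref{eq:s},
\[
F(w+D\ell)\le|s|+D\ell_y(\gamma)+CF\le M(w+D\ell)+C'F.
\]
Thus $F-M\le C'F/w$.
\end{proof}

The first step of the next proof is analogous to Fortier Bourque's use of Dehn
twists for the Teichm\"uller metric~\cite{FB}.

\begin{proposition}\label{prop:exist}
Every function $\xi$ listed in Theorem~\ref{thm:horo} lies in the closure of the
set of limits of multi-twist sequences. In particular, it is a horofunction.
\end{proposition}

\begin{proof}
Suppose first that $X\in\T$. Let $\alpha'$ be a multicurve, let $c_j\ge0$ be not
all zero, and let $g\in\Mod$. The points
$z_N:=g\prod_jT_{\alpha'_j}^{\lfloor Nc_j\rfloor}X$ are obtained by twisting $gX$
along $g\alpha'$. By~\eqref{eq:twist},
\[
\frac1N\Lambda(z_N,x)\longrightarrow
\Big\|\sum_jc_j\,\ell_x(g\alpha'_j)\,\alpha'_j\Big\|_X.
\]
Approximate $(\nu_j)$ by a weighting of some $\alpha'$. Approximate $(\mu_j)$ by a
weighting of a multicurve, using Lemma~\ref{lem:ergodic}, and then by a weighting
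of some $g\alpha'$, using Lemma~\ref{lem:orbit}. For suitable $c_j$, the function
displayed then approximates $\|\sum_j\ell_x(\mu_j)\nu_j\|_X$, as required.

Now let $X$ have nodes, and choose $X_n\to X$. Obtain $\nu_j^n$ from $\nu_j$ by
multiplying the weight of each node $\gamma$ by $w_n(\gamma)$. By
Lemma~\ref{lem:scale}, $(\nu_j^n)\in\cP_k$. Fix $x$, and put
$\kappa:=\sum_j\ell_x(\mu_j)\nu_j$ and $\kappa_n:=\sum_j\ell_x(\mu_j)\nu_j^n$.
By the first case, it suffices to show that $\|\kappa_n\|_{X_n}\to\|\kappa\|_X$.

Choose $y_n\in\Mod\cdot b$ and $s_n>0$ such that
$|s_n\ell_{y_n}-i(\kappa_n,\cdot)|\le\ell_{X_n}/n$ on $\ML$. Since
$i(\kappa_n,\Gamma)=0$, Proposition~\ref{prop:thin}(ii) applied to $y_n$ gives
\[
\|\kappa_n\|_{X_n}=(1+o(1))\max\Big\{
\max_{\eta\in\ML_\Gamma\setminus0}\frac{i(\kappa,\eta)}{\ell_{X_n}(\eta)},\
\max_{\gamma\in\Gamma}\frac{i(\kappa_n,\beta_\gamma)}{\ell_{X_n}(\beta_\gamma)}\Big\}+o(1).
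\]
By~\eqref{eq:dual}, the last ratio tends to the weight of $\gamma$ in $\kappa$.
So the limit is $\|\kappa\|_X$.
\end{proof}

\begin{theorem}\label{thm:horo}
The horofunctions of $L^*$ are exactly the functions
\[
\xi(x)=\log\Big\|\sum_j\ell_x(\mu_j)\nu_j\Big\|_X-\log\Big\|\sum_j\ell_b(\mu_j)\nu_j\Big\|_X,
\]
where $(\mu_j)$ is an ergodic family, $(\nu_j)\in\cP_k$ is non-zero, and $X$ is a
noded surface whose nodes cross none of the $\nu_j$. The limits of multi-twist
sequences are dense among them.
\end{theorem}

\begin{proof}
In view of Proposition~\ref{prop:exist}, we need only show that every horofunction
has this form. Let $\psi_{z_n}\to\xi$. Then $s_n:=1/\Lambda(z_n,b)$ tends to zero,
and $s_n\Lambda(z_n,x)\to e^{\xi(x)}$. We pass to subsequences freely. By Bers'
theorem, we may write $z_n=g_nX_n$, where $g_n\in\Mod$ and $X_n\to X$ for a noded
surface $X$. Let $\Gamma$ be its set of nodes.

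\emph{Step 1: untwisting.}
Proposition~\ref{prop:thin}(i), with $y=g_n^{-1}b$, gives an integer $k_n(\gamma)$
for each node. Put $h_n:=g_n\prod_\gamma T_\gamma^{k_n(\gamma)}$. Then
$s_n\ell_b(h_n\beta_\gamma)$ is bounded for each node $\gamma$. The other curves
$\delta$ of the marking are fixed by the twists and have bounded length in $X_n$,
so $s_n\ell_b(h_n\delta)$ is bounded for them too. By~\eqref{eq:marking},
$s_nh_n\delta$ is bounded in $\ML$ for every curve $\delta$.

By~\eqref{eq:twist}, for each $x$,
\[
\ell_x(g_n\beta_\gamma)=|k_n(\gamma)|\,i(\beta_\gamma,\gamma)\,\ell_x(g_n\gamma)+O(1/s_n).
\]
Put $t_n(\gamma):=s_n\max\{1/\ell_{X_n}(\gamma),\,|k_n(\gamma)|/w_n(\gamma)\}$,
which does not depend on $x$. Proposition~\ref{prop:thin}(ii), with $y=g_n^{-1}x$,
and~\eqref{eq:dual} now give
\begin{equation}\label{eq:limit}
e^{\xi(x)}=\lim_n\max\Big\{
\max_{\eta\in\ML_\Gamma\setminus0}\frac{s_n\ell_x(h_n\eta)}{\ell_{X_n}(\eta)},\
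\max_{\gamma\in\Gamma}t_n(\gamma)\,\ell_x(g_n\gamma)\Big\}.
\end{equation}
So $t_n(\gamma)$ is bounded, and we may assume that $t_n(\gamma)g_n\gamma$
converges to some $\lambda_\gamma\in\ML$. Since $s_n/t_n(\gamma)\to0$, we have
$s_nh_n\gamma\to0$.

\emph{Step 2: recording $\lambda_\gamma$ as a weight on $\gamma$.}
For each integer $r\ge0$, put
\[
h_n^r:=h_n\prod_\gamma T_\gamma^{\lfloor rt_n(\gamma)/s_n\rfloor}.
\]
By~\eqref{eq:twist} and a diagonal argument, we may assume that $s_nh_n^r\delta$
converges to a lamination $B^r(\delta)$, for every $r$ and every curve $\delta$.
The same inequality gives
\begin{equation}\label{eq:r}
\big|\ell_x(B^r(\beta_\gamma))-r\,i(\beta_\gamma,\gamma)\,\ell_x(\lambda_\gamma)\big|
\le\ell_x(B^0(\beta_\gamma)).
\end{equation}
For fixed $r,r',\delta,\delta'$, we have
$i(h_n^r\delta,h_n^{r'}\delta')=O(1/s_n)$ and
$i(g_n\gamma,h_n^r\delta)=i(\gamma,\delta)$. Hence the laminations $B^r(\delta)$
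and $\lambda_\gamma$ have pairwise zero intersection number. They therefore lie in
the cone of an ergodic family $(\mu_j)$. Write
$\lambda_\gamma=\sum_j\lambda_{\gamma j}\mu_j$.

Proposition~\ref{prop:limitmap} gives $(\nu_j^r)\in\cP_k$ with
$B^r(\delta)=\sum_ji(\nu_j^r,\delta)\mu_j$. Now $B^r$ vanishes on the nodes, and
agrees with $B^0$ on curves in $S\setminus\Gamma$. So
\[
\nu_j^r=\nu_j'+\sum_\gamma a^r_{\gamma j}\,\gamma,
\]
where $\nu_j'\in\ML_\Gamma$ does not depend on $r$. Dividing~\eqref{eq:r} by $r$,
we find that $\sum_j(a^r_{\gamma j}/r-\lambda_{\gamma j})\ell_x(\mu_j)\to0$ as
$r\to\infty$, for every $x$. By Lemma~\ref{lem:lengths}, this implies
$a^r_{\gamma j}/r\to\lambda_{\gamma j}$. Since $\cP_k$ is closed,
Lemma~\ref{lem:scale} shows that the laminations
\[
\nu_j:=\nu_j'+\sum_\gamma\lambda_{\gamma j}\,\gamma
\]
form an element of $\cP_k$.

\emph{Step 3: the limit.}
Put $\kappa:=\sum_j\ell_x(\mu_j)\nu_j$. The functions $s_n\ell_x(h_n\,\cdot)$
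converge to $\sum_j\ell_x(\mu_j)\,i(\nu_j^0,\cdot)$ on curves, and hence uniformly
on compact subsets of $\ML$. On $\ML_\Gamma$ this limit equals $i(\kappa,\cdot)$.
The weight of $\gamma$ in $\kappa$ is $\ell_x(\lambda_\gamma)$.
So~\eqref{eq:limit} says that $e^{\xi(x)}=\|\kappa\|_X$. At $x=b$ this equals one,
so $(\nu_j)$ is non-zero.
\end{proof}

\section{Busemann points and the detour cost}
\label{sec:busemann}

\begin{lemma}\label{lem:ratio}
Let $\mu$ and $\rho$ be non-zero laminations, with ergodic components $\mu_j$ and
$\rho_l$. Then
\[
\sup_{x\in\T}\frac{\max_l\ell_x(\rho_l)}{\max_j\ell_x(\mu_j)}
\]
equals $\max_jf_j$ if $\rho=\sum_jf_j\mu_j$ with $f_j\ge0$, and is infinite if
$\rho$ is not of this form.
\end{lemma}

\begin{proof}
The first case follows from Lemma~\ref{lem:lengths}. In the second,
$\sup_\eta i(\rho,\eta)/i(\mu,\eta)$ is infinite by~\cite[Lemma~6.4]{W}.
Letting $x$ tend to $[\eta]$ shows that $\ell_x(\rho)/\ell_x(\mu)$ is unbounded.
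\end{proof}

\begin{theorem}\label{thm:busemann}
The map $[\mu]\mapsto\xi_\mu$ is a bijection from $\PML$ to the set of Busemann
points of $L^*$. The detour distance between $\xi_\mu$ and $\xi_\rho$ is
$\log(\max_jf_j/\min_jf_j)$ if $\rho=\sum_jf_j\mu_j$ with all $f_j>0$, and is
infinite otherwise.
\end{theorem}

\begin{proof}
Let $\xi$ be a Busemann point. In Theorem~\ref{thm:horo}, discard the indices with
$\nu_j=0$. This gives $e^{\xi(x)}=N(\ell_x(\mu_1),\dots,\ell_x(\mu_k))$, where $N$
is continuous, homogeneous, non-decreasing, and positive on $\R_+^k\setminus0$.
Take $z_n$ as in~\eqref{eq:bus}. The value of $N$ on the vector
$(\Lambda(z_n,b)\ell_{z_n}(\mu_j))_j$ tends to one. So, along a subsequence, this
vector tends to some $u$ with $N(u)=1$. From
$\ell_x(\mu_j)\le\Lambda(z_n,x)\ell_{z_n}(\mu_j)$ we get
$\ell_x(\mu_j)\le e^{\xi(x)}u_j$. Hence $u_j>0$, and
$e^{\xi(x)}\ge\max_j\ell_x(\mu_j)/u_j$. The opposite inequality holds because $N$
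is non-decreasing and $N(u)=1$. Thus $\xi=\xi_\mu$ for $\mu=\sum_j\mu_j/u_j$.

Conversely, let $\mu=\mu_1+\dots+\mu_k$ be given. Extend its components to a
maximal ergodic family $(\mu_1,\dots,\mu_m)$. Given $Y\in\T$, follow backwards
from $Y$ the stretch line~\cite{Th} of a complete geodesic lamination containing
all their supports. This is a geodesic ray $z_t$ for $L^*$, along which
$\ell_{z_t}(\mu_j)=e^{-t}\ell_Y(\mu_j)$. Its limit $\xi^Y$ is Busemann, and
\begin{equation}\label{eq:ray}
e^{\xi^Y(x)-\xi^Y(Y)}=\lim_{t\to\infty}e^{-t}\Lambda(z_t,x)
\ge\max_{j\le m}\frac{\ell_x(\mu_j)}{\ell_Y(\mu_j)}.
\end{equation}
By the first paragraph, $\xi^Y=\xi_\rho$ for some $\rho$. By~\eqref{eq:ray} and
Lemma~\ref{lem:ratio}, each $\mu_j$ is proportional to a component of $\rho$.
By maximality, $\rho$ has no other components. So the left side
of~\eqref{eq:ray} is $\max_ja_j\ell_x(\mu_j)$, for some $a_j>0$. Taking $x=Y$
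gives $a_j\le1/\ell_Y(\mu_j)$. Therefore~\eqref{eq:ray} is an equality.

By Lemma~\ref{lem:lengths}, there are $Y_n\in\T$ and $c_n>0$ such that
$c_n\ell_{Y_n}(\mu_j)$ tends to one for $j\le k$, and to infinity for $j>k$. Then
$\xi^{Y_n}\to\xi_\mu$, and $\xi_\mu\le\xi^{Y_n}+o(1)$ uniformly on $\T$. Take
$z_n$ far enough along the ray from $Y_n$ that $\psi_{z_n}\to\xi_\mu$ and
$L(z_n,b)+\xi^{Y_n}(z_n)\to0$. Since $L(z_n,b)+\xi_\mu(z_n)$ is non-negative,
it also tends to zero. So $\xi_\mu$ is Busemann by~\eqref{eq:bus}.

Finally, $H(\xi_\mu,\xi_\rho)=\sup(\xi_\rho-\xi_\mu)$ is computed by
Lemma~\ref{lem:ratio}. This gives the detour distance, which vanishes only when
$[\mu]=[\rho]$.
\end{proof}

\begin{corollary}\label{cor:differ}
If $d=1$, then every horofunction is Busemann, and the boundary is homeomorphic to
$\PML$. If $d\ge2$, then some horofunctions are not Busemann, and some sequences
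converge in the Thurston compactification but not in that of $L^*$.
\end{corollary}

\begin{proof}
If $d=1$, then $k=1$ in Theorem~\ref{thm:horo}. So $[\mu]\mapsto\xi_\mu$ is a
continuous bijection from $\PML$ to the boundary.

Otherwise, let $\alpha$ and $\alpha'$ be distinct disjoint curves.
By Proposition~\ref{prop:two}, we may take $\nu_1=\nu_2$ in
Theorem~\ref{thm:horo}. So $\log\ell_x(\alpha+\alpha')$ is a horofunction, up to
a constant. By Lemmas~\ref{lem:ratio} and~\ref{lem:lengths}, it is not of the form
$\xi_\mu$.

Now pinch $\alpha$ and $\alpha'$ to lengths $1/n$ and $c/n$, keeping the other
coordinates fixed. For every $c>0$, the Thurston limit is $[\alpha+\alpha']$.
By Proposition~\ref{prop:thin}, the limiting horofunction is
$\xi_{\alpha+\alpha'/c}$. Alternating between two values of $c$ gives the required
sequence.
\end{proof}

\section{Quasi-isometries}
\label{sec:qi}

Let $E_x(\eta)$ be the square root of the extremal length of $\eta$ on $x$.
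Kerckhoff's formula~\cite{Ke} states that
$e^{d_T(x,y)}=\sup_\eta E_y(\eta)/E_x(\eta)$.

Let $\ell_0$ be a Bers constant for the surfaces under consideration. Call a
marking \emph{short} on $x$ if its pants curves have length at most $\ell_0$, and
each $\beta_\alpha$ is a shortest curve in its orbit under $T_\alpha$. Every point
has a short marking. Every marking is short on some point having prescribed pants
lengths in $(0,\ell_0]$: choose any point with those lengths and apply Dehn twists.

Put $\omega(\ell):=2+\log(\ell_0/\ell)$. A short dual consists of one or two
perpendicular crossings of the collar, joined by arcs of bounded length in the
thick part. With $\ell=\ell_x(\alpha)$, we have the standard
estimates~\cite{Mas,Min}
\begin{equation}\label{eq:sizes}
\ell_x(\beta_\alpha)\asymp\omega(\ell),\qquad
E_x(\alpha)\asymp\ell^{1/2},\qquad E_x(\beta_\alpha)\asymp\ell^{-1/2}.
\end{equation}

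\begin{lemma}[Lenzhen--Rafi--Tao]\label{lem:lrt}
Let $\mk$ be short on $x$. For all curves $\eta$ and all $y\in\T$,
\begin{align*}
\ell_x(\eta)&\asymp\sum_{\delta\in\mk}i(\eta,\delta)\,\ell_x(\bar\delta),&
\Lambda(x,y)&\asymp\max_{\delta\in\mk}\ell_y(\delta)/\ell_x(\delta),\\
E_x(\eta)&\asymp\sum_{\delta\in\mk}i(\eta,\delta)\,E_x(\bar\delta),&
e^{d_T(x,y)}&\asymp\max_{\delta\in\mk}E_y(\delta)/E_x(\delta).
\end{align*}
\end{lemma}

\begin{proof}
The formulas on the left are \cite[Proposition~3.1]{LRT} when the marking is
chosen greedily. We check that any short marking will do.

Letting $y$ tend to a boundary point in~\eqref{eq:marking} gives that inequality
with any $i(\eta',\cdot)$ in place of $\ell_y$. By the greedy case, $E_y$ is
comparable to a positive combination of such functions. So~\eqref{eq:marking}
holds for $E_y$ too. This proves both upper bounds on the left.

The lower bound for $E_x$ follows from~\eqref{eq:sizes} and Minsky's inequality
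$i(\eta,\delta)\le E_x(\eta)E_x(\delta)$. The collar lemma gives
$i(\eta,\alpha)\ell_x(\beta_\alpha)\lesssim\ell_x(\eta)$. Some perpendicular across
the collar of $\alpha$ meets $\eta$ at most $\ell_x(\eta)/\ell_x(\alpha)$ times, by
averaging, and a bounded arc in the thick part meets it $O(\ell_x(\eta))$ times.
So $i(\eta,\beta_\alpha)\ell_x(\alpha)\lesssim\ell_x(\eta)$ as well.

The formulas on the right follow from those on the left and the two versions
of~\eqref{eq:marking}.
\end{proof}

Say that $x'$ is a \emph{partner} of $x$ if some marking is short on both, and
\[
\ell_{x'}(\alpha)=\frac{2\ell_x(\alpha)}{\omega(\ell_x(\alpha))}
\qquad\text{for each of its pants curves $\alpha$.}
\]
The map $\ell\mapsto2\ell/\omega(\ell)$ is an increasing bijection of
$(0,\ell_0]$. So every point has a partner, and every point is the partner of some
point. The relation is invariant under $\Mod$.

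\begin{proposition}\label{prop:compare}
There is a constant $C$ such that, if $x'$ and $y'$ are partners of $x$ and $y$,
then
\[
2d_T(x',y')\le\dsym(x,y)+C\qquad\text{and}\qquad L(x,y)\le2d_T(x',y')+C.
\]
\end{proposition}

\begin{proof}
Let $\mk_x$ and $\mk_y$ be the markings involved, with pants decompositions $P_x$
and $P_y$. For $\alpha\in P_x$ of length $\ell=\ell_x(\alpha)$, put
$\theta_x(\alpha)=\theta_x(\bar\alpha):=\sqrt{\ell\,\omega(\ell)}$. This is bounded
and increasing in $\ell$. By~\eqref{eq:sizes}, for all $\delta\in\mk_x$,
\[
\ell_x(\delta)\asymp\theta_x(\delta)E_{x'}(\delta)\qquad\text{and}\qquad
E_{x'}(\delta)E_{x'}(\bar\delta)\asymp1.
\]
Define $\theta_y$ in the same way. For $\delta\in\mk_x$ and $\delta'\in\mk_y$, put
\[
I(\delta,\delta'):=\frac{i(\delta,\delta')}{E_{x'}(\delta)E_{y'}(\delta')},
\qquad D:=\max_{\delta,\delta'}I(\delta,\delta').
\]
Lemma~\ref{lem:lrt} gives $e^{d_T(x',y')}\asymp D$, and
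\[
\Lambda(x,y)\asymp\max_{\delta,\delta'}I(\delta,\delta')\frac{\theta_y(\delta')}{\theta_x(\delta)},
\qquad
\Lambda(y,x)\asymp\max_{\delta,\delta'}I(\delta,\delta')\frac{\theta_x(\delta)}{\theta_y(\delta')}.
\]
Multiplying these yields $D^2\lesssim\Lambda(x,y)\Lambda(y,x)$, which is the first
inequality.

For the second, we show that each term in the formula for $\Lambda(x,y)$ is
$\lesssim D^2$. Note that $D\gtrsim1$. Let $\delta\in\{\alpha,\beta\}$, where
$\alpha\in P_x$ and $\beta$ is its dual in $\mk_x$.

Suppose that $\alpha\notin P_y$. Then $\alpha$ crosses a curve of $P_y$, so
$D\gtrsim1/E_{x'}(\alpha)\gtrsim1/\theta_x(\alpha)$. As $\theta_y$ is bounded, the
term is $\lesssim D^2$.

Suppose that $\alpha\in P_y$, and that $\delta'$ is $\alpha$ or its dual $\beta'$
in $\mk_y$. If $\ell_y(\alpha)\le\ell_x(\alpha)$, then
$\theta_y(\alpha)\le\theta_x(\alpha)$. Otherwise, since $\omega$ is decreasing,
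\[
\theta_y(\alpha)/\theta_x(\alpha)\le\sqrt{\ell_{y'}(\alpha)/\ell_{x'}(\alpha)}
\lesssim I(\alpha,\beta')\le D.
\]
In both cases the term is $\lesssim D^2$.

In the remaining case, $\delta'$ is disjoint from $\alpha$ and distinct from it.
The term vanishes unless $\delta=\beta$. The curve $\delta'$ meets the pairs of
pants of $P_x$ adjacent to $\alpha$ in arcs that miss $\alpha$, and each such arc
crosses $\beta$ a bounded number of times. So
\[
i(\beta,\delta')\lesssim\sum_{\alpha''\in P_x}i(\alpha'',\delta')\lesssim D\,E_{y'}(\delta').
\]
Since $\theta_x(\beta)E_{x'}(\beta)\asymp\ell_x(\beta)\gtrsim1$, the term is
$\lesssim D$.
\end{proof}

Choose a partner $\Phi(x)$ of each $x$. Taking $y=x$ in the proposition shows that
any two partners of $x$ are at bounded $d_T$-distance. Hence
\[
\Phi\colon(\T,\dsym)\to(\T,d_T)
\]
is a quasi-isometry, and it commutes with $\Mod$ up to a uniformly bounded error.

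The next lemma provides the exceptional maps. Rough isometries between
Teichm\"uller spaces were built from Fenchel--Nielsen coordinates in a similar way
in~\cite{JLP,Pan2}.

\begin{lemma}\label{lem:chi}
Let $\chi$ be a bijection from the curves of $S$ to those of $S'$ such that
$i(\chi\delta,\chi\eta)\asymp i(\delta,\eta)$. Then there is a rough isometry
$f\colon\T(S)\to\T(S')$ with $\ell_{f(x)}(\chi\eta)\asymp\ell_x(\eta)$ for all $x$
and $\eta$.
\end{lemma}

\begin{proof}
Take a short marking on $x$, with pants decomposition $P$. Then $\chi P$ is a pants
decomposition. The curve $\chi\beta_\alpha$ crosses $\chi\alpha$ a bounded positive
number of times and misses the rest of $\chi P$. So, after twisting, we can find a
dual $\beta'_\alpha$ of $\chi\alpha$ that meets $\chi\beta_\alpha$ a bounded number
of times. Let $f(x)$ be a point on which this new marking is short, with
$\ell_{f(x)}(\chi\alpha)=\ell_x(\alpha)$ for all $\alpha\in P$.

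Each of $\beta'_\alpha$ and $\chi\beta_\alpha$ is homotopic to a bounded edge path
in the graph formed by $\chi\alpha$ and the other. Therefore
\[
i(\cdot,\chi\alpha)+i(\cdot,\beta'_\alpha)\asymp i(\cdot,\chi\alpha)+i(\cdot,\chi\beta_\alpha).
\]
Since $\ell\lesssim\omega(\ell)$, Lemma~\ref{lem:lrt} gives
$\ell_{f(x)}(\chi\eta)\asymp\ell_x(\eta)$. So $f$ changes $L$ by a bounded amount.
The same construction for $\chi^{-1}$ gives a coarse inverse.
\end{proof}

For each of the three pairs in Theorem~\ref{thm:distinct}, there is a standard
bijection between the sets of curves~\cite[Lemma~2.1]{Luo}. It is the identity on
slopes for $\{S_{1,1},S_{0,4}\}$. For the other two pairs, it comes from the
quotient by the hyperelliptic involution. It multiplies each intersection number
by $1/2$, $1$, or $2$, so Lemma~\ref{lem:chi} applies to it.

\begin{theorem}\label{thm:qi}
If $S$ is not $S_{0,4}$, $S_{1,1}$, or $S_{1,2}$, then every quasi-isometry of
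$(\T(S),L)$ is at bounded $\dsym$-distance from an element of $\Mod$.
For each of these three surfaces, the conclusion fails even for rough isometries.
\end{theorem}

\begin{proof}
A quasi-isometry $f$ of $L$ is also one of $\dsym$, so conjugating it by $\Phi$
gives a quasi-isometry of $d_T$. For $d\ge2$, every quasi-isometry of $d_T$ is at
bounded distance from an isometry~\cite[Theorem~1.1]{EMR}. If $S\ne S_{1,2}$, this
isometry is an element $g$ of $\Mod$~\cite{Roy,EK}. Since $\Phi$ coarsely commutes
with $g$, the map $f$ is at bounded distance from $g$.

For $S_{0,4}$ and $S_{1,1}$, let $\chi$ be the map $s\mapsto2s$ on slopes. For
$S_{1,2}$, transport from $S_{0,5}$ a mapping class that moves the puncture which
is the image of the two punctures of $S_{1,2}$. The resulting $\chi$ takes some
separating curve to a non-separating one. In each case, $\chi$ satisfies the
hypothesis of Lemma~\ref{lem:chi} and is not induced by a mapping class.
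If the associated rough isometry were at bounded distance from $g\in\Mod$, then
$\ell_{gx}(\chi\eta)/\ell_{gx}(g\eta)$ would be bounded. Pinching $g\eta$ alone
would give $\chi\eta=g\eta$ for every curve $\eta$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:distinct}
Let $S$ and $S'$ be non-homeomorphic. Then $(\T(S),L)$ and $(\T(S'),L)$ are
quasi-isometric if and only if $\{S,S'\}$ is $\{S_{1,1},S_{0,4}\}$,
$\{S_{1,2},S_{0,5}\}$, or $\{S_{2,0},S_{0,6}\}$. In these cases they are roughly
isometric.
\end{theorem}

\begin{proof}
Composing with the maps $\Phi$ of the two surfaces turns a quasi-isometry for $L$
into one for $d_T$. Bowditch~\cite{Bow} proved that the Teichm\"uller metrics of
non-homeomorphic surfaces are quasi-isometric only for the three pairs listed.
For these pairs, Lemma~\ref{lem:chi} gives a rough isometry.
\end{proof}

\end{document}
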